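\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\title{A Mean-field Limit for Classical Particles with Strongly Singular Repulsion in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks[1]

\theoremstyle{plain}\newtheorem{theorem}{Theorem}[section]
\theoremstyle{plain}\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RRR}{\mathbb{R}}
\newcommand{\PPP}{\mathbb{P}}
\newcommand{\QQQ}{\mathbb{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ksh}{K^{\mathrm{sh}}}
\newcommand{\Klg}{K^{\mathrm{lg}}}
\newcommand{\one}{\mathbf{1}}

\newcounter{remarks}
\begin{document}

\maketitle

\begin{abstract}
We study $N$ classical particles in $\RRR^d$ that repel each other with the force $N^{-1}x/|x|^{\alpha+1}$, without cutoff and without noise. For large $d$, the Vlasov equation has so far been derived for exponents up to about $d/2$. We go beyond this range, into a regime where a diverging number of particles is deflected by an angle of order one. First, for independent initial data, we prove the mean-field limit for $d/2\le\alpha\le(\frac23-o(1))d$. Second, for independent data conditioned to have bounded pair energies, we prove it for $d/2\le\alpha\le(1-o(1))d$. To leading order in $d$, this reaches the limit of local integrability of the force. Both results come with a polynomial rate and hold on a time interval that does not depend on $N$.
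\end{abstract}

\noindent\textbf{MSC class:} 35Q83, 70F45, 82C22, 82C40

\section{Introduction}

A system of $N$ identical classical particles in $\RRR^d$ is described by the positions and velocities $Z_i=(X_i,V_i)$. In the mean-field scaling they obey Newton's equations
\begin{equation}\label{newton}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K(X_i-X_j).
\end{equation}
In this article $K$ is the repulsive Riesz force
\begin{equation}\label{riesz}
K(x)=\frac{x}{|x|^{\alpha+1}}=-\nabla\frac{|x|^{-s}}{s},\qquad s=\alpha-1>0.
\end{equation}
It is locally integrable for $\alpha<d$, and $\alpha=d-1$ is the Coulomb force. If the initial positions are distinct, then by conservation of energy \eqref{newton} has a unique global solution.

For large $N$ one hopes to replace \eqref{newton} by the Vlasov equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E(t,\cdot)=K*\rho_t,\qquad\rho_t=\int f_t\,dv.
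\end{equation}
More precisely, let the initial data be sampled from $f_0$. Then most particles should stay close to the characteristics $\bar Z_i=(\bar X_i,\bar V_i)$, defined by
\begin{equation}\label{char}
\dot{\bar X}_i=\bar V_i,\qquad\dot{\bar V}_i=E(t,\bar X_i),\qquad\bar Z_i(0)=Z_i(0).
\end{equation}
To decide for which singular forces this is true is a long-standing problem, see the review \cite{jabin}.

A simple count shows what to expect. Two particles with relative speed of order one deflect each other strongly when they come within the distance
\begin{equation}\label{landau}
\varepsilon=N^{-1/(\alpha-1)},
\end{equation}
at which their interaction energy is of order one. The number of such collisions per unit time should be of order $N^2\varepsilon^{d-1}$. This is $o(N)$ whenever $\alpha<d$, so the Vlasov equation should be valid up to that exponent. However, the number diverges as soon as $\alpha>(d+1)/2$. The outcome of a collision depends on the positions on the scale $\varepsilon$, and a deflected particle may collide again, so these events are hard to control. In high dimensions, the best available result \cite{DJ} covers $\alpha<\frac d2+\frac15+O(\frac1d)$. It relies on velocity averaging in $L^2$. As its authors point out, this can gain at most half a derivative, which corresponds to $\alpha=(d+1)/2$.

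We show that for large $d$ the mean-field limit holds far beyond this exponent. For independent data we reach $\alpha\le\beta d$ with any $\beta<2/3$, see Theorem~\ref{thm1}. If the data are conditioned to contain no pair closer than $\varepsilon$, we reach $\alpha\le\beta d$ with any $\beta<1$, see Theorem~\ref{thm2}. For $\beta$ close to one, the count above gives almost $N$ collisions, and collisions of many particles at once have to be taken into account.

The proof compares \eqref{newton} with an auxiliary dynamics. In this dynamics, the short-range part of the force is kept exactly and the long-range part is replaced by the mean field. The auxiliary system splits into clusters of bounded size. Along its trajectories, the long-range force differs from the mean field by a negative power of $N$, with an exponent that does not depend on $d$. The main point is that a repulsive cluster amplifies this error only by a fixed power of $1/\varepsilon$, that is, by $N^{O(1/d)}$. We prove such a bound for every trajectory of the cluster, whatever multiple or repeated collisions it contains. For large $d$ the small error then beats the amplification. We do not reach the Coulomb exponent $d-1$, and the method gives nothing in low dimensions.

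We close the introduction by discussing earlier work. For Lipschitz forces the mean-field limit goes back to Braun and Hepp \cite{BH} and Dobrushin \cite{dob}. Bounded forces were treated by Jabin and Wang \cite{JW}, and singularities with $\alpha<1$ by Hauray and Jabin \cite{HJ}. Grass \cite{grass} considered $\alpha\le4/3$ in $d=3$. Bresch, Duerinckx and Jabin \cite{BDJ} covered all locally square integrable forces, i.e., $\alpha<d/2$. The refinement by Duerinckx and Jabin \cite{DJ} gives the range quoted above and includes the Coulomb force in $d=2$. These two results need no sign condition and hold as long as $f$ stays regular. Nam and Nguyen \cite{NN} reach $\alpha<(d+1)/2$ in the presence of a vanishing velocity diffusion. Very recently, He and Lin \cite{HL} treated the attractive Coulomb force in $d=3$ for short times, see \cite{HL2} for the repulsive case. Note that there $\alpha=2=(d+1)/2$. Larger exponents have been accessible for monokinetic data \cite{serfaty}, or with an $N$-dependent cutoff \cite{HJ}; for results with cutoff see also \cite{BP,LP,grass,FP}.

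Several of our tools have precedents. The comparison with auxiliary trajectories by a law of large numbers is used in \cite{BP,LP}, and particles with close encounters are treated as a separate class in \cite{grass,FP}. Bounds on the size of collision clusters are classical for dilute gases \cite{lanford,sinai,BGSS}. The induction in Lemma~\ref{lem:partition}, which splits a system into separated groups, is related to arguments that bound the number of collisions of finitely many particles \cite{vaserstein,illner,BD}.

\section{Main Results}

Throughout, $f_0$ is a bounded probability density on $\RRR^{2d}$ with compact support, and $\alpha<d-1$. We call $f$ a \emph{regular solution} of \eqref{vlasov} on $[0,T]$ if $\sup_{t\le T}\|\rho_t\|_\infty<\infty$ and $f_t$ is the push-forward of $f_0$ under the flow \eqref{char}. Since $|x|^{-\alpha-1}$ is locally integrable, the field $E$ is then bounded and continuous, and
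\begin{equation}
L:=\sup_{t\le T}\|\nabla_xE(t,\cdot)\|_\infty<\infty,
\end{equation}
where we use the operator norm. A regular solution exists for some $T>0$, see, e.g., \cite{HJ}. We write $\QQQ=f_0^{\otimes N}$ for the law of independent initial data.

\begin{theorem}\label{thm1}
For every $\beta\in(\frac12,\frac23)$ there are $\kappa>0$ and $C_\beta>0$, depending only on $\beta$, such that the following holds. Let $d/2\le\alpha\le\beta d$, and let $f$ be a regular solution of \eqref{vlasov} on $[0,T]$ with
\begin{equation}\label{dim}
C_\beta\big(1+T\sqrt L\big)\le d.
\end{equation}
Let $Z_1,\dots,Z_N$ solve \eqref{newton} with initial data distributed according to $\QQQ$. Then there is $C>0$, independent of $N$, such that with probability at least $1-CN^{-\kappa}$,
\begin{equation}\label{main}
\#\Big\{i:\ \sup_{t\le T}|Z_i(t)-\bar Z_i(t)|>N^{-\kappa}\Big\}\le N^{1-\kappa}.
\end{equation}
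\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\setcounter{enumi}{\theremarks}
\item\label{rem:chaos} The theorem implies propagation of chaos. By symmetry, a given index belongs to the set in \eqref{main} with probability $O(N^{-\kappa})$. Hence, for each fixed $j$, the law of $(Z_1(t),\dots,Z_j(t))$ is within $O(N^{-\kappa})$ of $f_t^{\otimes j}$ in the bounded Lipschitz distance, uniformly in $t\le T$.

\item\label{rem:time} Condition \eqref{dim} restricts both the dimension and the time. For $d\ge2C_\beta$, it allows all times up to $d/(2C_\beta)$ in the natural unit $L^{-1/2}$. For fixed $d$ we do not cover the whole lifespan of $f$. The reason is that over long times the mean field can bring the same particles together again and again.

\item\label{rem:all} The proof also describes the exceptional particles. Every particle stays within $N^{-\kappa}$ of its trajectory under the auxiliary dynamics \eqref{aux}.
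\setcounter{remarks}{\value{enumi}}
\end{enumerate}

For $\alpha>d/2+1$, independent data contain pairs whose interaction energy diverges with $N$. It is natural to exclude these, just as overlapping spheres are excluded in the derivation of the Boltzmann equation \cite{lanford}. With $\varepsilon$ from \eqref{landau}, we define
\begin{equation}\label{cond}
\PPP=\QQQ\big(\,\cdot\,\big|\,|X_i(0)-X_j(0)|\ge\varepsilon\text{ for all }i\ne j\big).
\end{equation}

\begin{theorem}\label{thm2}
For every $\beta\in(\frac12,1)$ there are $\kappa>0$ and $C_\beta>0$, depending only on $\beta$, such that the following holds. Let $d/2\le\alpha\le\beta d$, and let $f$ be a regular solution of \eqref{vlasov} on $[0,T]$ that satisfies \eqref{dim}. Let $Z_1,\dots,Z_N$ solve \eqref{newton} with initial data distributed according to $\PPP$. Then there is $C>0$ such that, for all large $N$, \eqref{main} holds with probability at least $1-CN^{-\kappa}$.
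\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\setcounter{enumi}{\theremarks}
\item The conditioning concerns only the initial time, and the force is not modified. For fixed $j$, the $j$-particle marginal of $\PPP$ is within $O(N\varepsilon^d)=O(N^{-\kappa})$ of $f_0^{\otimes j}$ in total variation, see \eqref{ruelle}. Thus Remarks~\ref{rem:chaos}--\ref{rem:all} remain valid.

\item The restriction $\beta<2/3$ in Theorem~\ref{thm1} ensures that clusters have at most two particles. We need this to follow the fast particles created by initially close pairs. We do not know whether Theorem~\ref{thm1} holds for all $\beta<1$.

\item The constant $C_\beta$ from our proof is large, and it diverges as $\beta$ approaches the end of the admissible interval. We have not tried to optimize it.

\item Repulsion is essential here. For the attractive force with $\alpha>3$, two particles fall into each other in finite time for an open set of initial data.
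\setcounter{remarks}{\value{enumi}}
\end{enumerate}

\section{Proofs}

\noindent\textbf{Notation.} The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $d,\alpha,\beta,T$ and $f$, but not on $N$ or on the particle configuration. Quantities that must not depend on $d$ are given their own names. We always assume that $N$ is large enough.

Two points $x,x'$ outside a ball around the origin can be joined outside this ball by a path of length at most $\frac\pi2|x-x'|$. Since $|\nabla K(x)|=\alpha|x|^{-s-2}$, this gives
\begin{equation}\label{Klip}
|K(x)-K(x')|\le2\alpha\,|x-x'|\,\min(|x|,|x'|)^{-s-2}.
\end{equation}

\subsection{Stability Estimates}

The first lemma says that the close encounters of $k$ repelling particles are concentrated around a bounded number of times. It is crucial that this number depends neither on $d$ nor on $s$.

\begin{lemma}\label{lem:partition}
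For every integer $k\ge1$ there are $n_k\ge1$ and $s_k\ge2$, depending only on $k$, with the following property. Let $s\ge s_k$, $g>0$ and $j\le k$. On a compact interval $J$, let $x_1,\dots,x_j$ be a solution in $\RRR^d$, with pairwise distinct positions, of
\begin{equation}\label{kbody}
\ddot x_i=g\sum_{l\ne i}K(x_i-x_l)+G_i(t).
\end{equation}
Assume that the $G_i$ are continuous and that, for some continuous $h\ge0$,
\begin{equation}\label{tidal}
|G_i-G_l|\le h\,|x_i-x_l|,\qquad\int_J\dist(t,\partial J)\,h(t)\,dt\le\frac1{60}.
\end{equation}
Then $J$ can be cut into at most $n_k$ intervals whose set of endpoints $\cT$ satisfies
\begin{equation}\label{partition}
\int_J\dist(t,\cT)\,q(t)\,dt\le C(k,s),\qquad q:=g\sum_{i<l}|x_i-x_l|^{-s-2}.
\end{equation}
\end{lemma}

\begin{proof}
We fix $k$ and use induction on $j$, with $1/60$ in \eqref{tidal} replaced by $\eta_j=(2k-j)/(60k)$. Note that $1/60\le\eta_j\le1/30$. The case $j=1$ is trivial, so let $j\ge2$.

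\medskip
\noindent\textbf{Step 1: Polar variables.} Let $x\in\RRR^{jd}$ be the vector of the $x_i$ with their mean subtracted, and define $G$ from the $G_i$ in the same way. Then $|x|^2=j^{-1}\sum_{i<l}|x_i-x_l|^2$, and hence $|G|\le h|x|$. With $U=\frac gs\sum_{i<l}|x_i-x_l|^{-s}$ we have $\ddot x=-\nabla U+G$ and $-x\cdot\nabla U=sU$. We set
\begin{equation}
r=|x|,\qquad\hat x=\frac xr,\qquad w=\sqrt{|\dot x|^2+2U},\qquad y=\frac wr,
\end{equation}
and define $\vartheta\in(0,\pi)$ by $\dot r=w\cos\vartheta$. From $w\dot w=\dot x\cdot G$ we get
\begin{equation}\label{wy}
\frac{|\dot w|}w\le\frac hy,\qquad|\dot y|\le y^2+h.
\end{equation}
Since $s\ge2$,
\begin{equation}
\ddot r=\frac{|\dot x|^2-\dot r^2+sU}r+\hat x\cdot G\ge\frac{w^2\sin^2\vartheta}r+\hat x\cdot G.
\end{equation}
Therefore
\begin{equation}
\frac d{dt}\cos\vartheta\ge y\sin^2\vartheta+\frac1w\Big(\hat x-\frac{\dot r\,\dot x}{w^2}\Big)\cdot G.
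\end{equation}
The vector in brackets has squared length $1-2\dot r^2/w^2+\dot r^2|\dot x|^2/w^4\le\sin^2\vartheta$. With $\nu:=y\sin\vartheta$, we obtain
\begin{equation}\label{theta}
\dot\vartheta\le-\nu+\frac hy.
\end{equation}
Moreover, $r^2\nu^2=(|\dot x|^2-\dot r^2)+2U$, so that
\begin{equation}\label{nu}
|\dot{\hat x}|\le\nu,\qquad\frac U{r^2}\le\nu^2\le y\nu.
\end{equation}

\medskip
\noindent\textbf{Step 2: A first partition.} We claim that $J$ can be cut into at most eight intervals, with set of endpoints $\cT_0$, such that
\begin{equation}\label{step2}
\int_J\nu\,dt\le11,\qquad\dist(t,\cT_0)\,y(t)\le5e^6\quad\text{for all }t\in J.
\end{equation}
We cut $J$ at its midpoint. By translation and time reversal, it suffices to treat an interval $[0,t_*]$ with $\int_0^{t_*}th\,dt\le1/30$. Let $t_1>0$ be the first time with $ty(t)=1/2$, and let $t_1=t_*$ if there is none. On $[0,t_1]$ we have $ty\le1/2$. Integrating by parts and using \eqref{wy}, we find
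\begin{equation}
\int_0^{t_1}y\,dt\le\frac12+\int_0^{t_1}t(y^2+h)\,dt\le\frac12+\frac12\int_0^{t_1}y\,dt+\frac1{30}.
\end{equation}
Hence $\int_0^{t_1}\nu\le\int_0^{t_1}y\le2$.

Suppose now that $t_1<t_*$. By \eqref{wy}, $\frac d{dt}y^{-1}\le1+hy^{-2}$. As long as $y^{-1}\le3t$ has held since the time $t_1$, it follows that
\begin{equation}
y(t)^{-1}\le2t_1+(t-t_1)+\frac{9t}{30}<3t.
\end{equation}
Thus $y^{-1}\le3t$ on all of $[t_1,t_*]$, and $\int_{t_1}^{t_*}h/y\le1/10$. By \eqref{wy} and \eqref{theta}, on this interval $\log w$ varies by at most $1/10$, the angle $\vartheta$ never increases by more than $1/10$, and $\int\nu\le\pi+1/10$. Adding up both halves of $J$ gives the first bound in \eqref{step2}.

Let $t_2\le t_3$ be the first times in $[t_1,t_*]$ at which $\vartheta\le2\pi/3$ and $\vartheta\le\pi/3$, respectively. Again we take $t_*$ if there is no such time. Ignoring intervals of length zero, we have the following three cases.
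\begin{itemize}
\item On $[t_1,t_2]$ we have $\dot r\le-w/2$. Integrating from $t$ to $t_2$ gives $(t_2-t)y(t)\le3$.
\item On $[t_2,t_3]$ we have $\sin\vartheta\ge0.8$, so $\int_{t_2}^{t_3}y\le5$. By \eqref{wy}, $\log y$ varies by at most $6$. Hence $(t_3-t_2)y(t)\le5e^6$.
\item On $[t_3,t_*]$ we have $\dot r\ge0.4\,w$. Integrating from $t_3$ to $t$ gives $(t-t_3)y(t)\le3$.
\end{itemize}
This proves \eqref{step2}. Together with \eqref{nu}, it yields
\begin{equation}\label{Ubound}
\int_J\dist(t,\cT_0)\,\frac U{r^2}\,dt\le55e^6.
\end{equation}

\medskip
\noindent\textbf{Step 3: Splitting into groups.} Let $\gamma=k^{-2}$. We refine the partition into at most $8+220k^2$ intervals $I$, on each of which $\int_I\nu\le\gamma/20$. By \eqref{nu}, each of the normalized distances $a_{il}=|x_i-x_l|/r$ varies by at most $\gamma/10$ on $I$. We fix $I$ and distinguish two cases.

Suppose first that $a_{il}\ge\gamma/4$ for all $i\ne l$ at the left endpoint of $I$. Then $a_{il}\ge\gamma/8$ on $I$, and so $q\le64\gamma^{-2}sU/r^2$. By \eqref{Ubound}, the contribution of $I$ to \eqref{partition} is bounded, and we do not cut $I$ any further.

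Otherwise, there is a pair whose normalized distance is at most $0.35\gamma$ on all of $I$. Consider, at the left endpoint of $I$, the graph whose edges are the pairs with $a_{il}<\gamma$. It is not connected, because $\max a_{il}\ge k^{-1/2}\ge k\gamma$. So the particles split into two nonempty groups with $a_{il}\ge0.9\gamma$ on $I$ whenever $i$ and $l$ are in different groups. Such a pair is at least twice as far apart as the close pair, and thus $g|x_i-x_l|^{-s}\le2^{-s}sU$. The part $q_\times$ of $q$ that comes from these pairs therefore satisfies
\begin{equation}\label{cross}
q_\times\le2k^2\gamma^{-2}\,s\,2^{-s}\,\frac U{r^2}\qquad\text{on }I.
\end{equation}
We now regard the forces between the two groups as external. By \eqref{Klip}, each group solves a system of the form \eqref{kbody} on $I$, with $h$ replaced by $h'=h+2\alpha q_\times$. For $t\in I$, the distance to $\partial I$ is at most the distance to $\cT_0\supset\partial J$. Hence \eqref{Ubound} and \eqref{cross} give
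\begin{equation}
\int_I\dist(t,\partial I)\,h'\,dt\le\eta_j+220e^6k^6\,s(s+1)2^{-s}.
\end{equation}
We choose $s_k$ such that the last term is at most $1/(60k)$ for $s\ge s_k$. Then the right-hand side is at most $\eta_{j-1}$, and the induction hypothesis applies to both groups on $I$. We add the two resulting sets of endpoints to $\cT$. This controls the pairs inside the groups, while $q_\times$ is controlled by \eqref{Ubound} and \eqref{cross}.

In each induction step, the number of intervals is multiplied by at most $2(8+220k^2)$. Thus we can take $n_k=(456k^2)^k$.
\end{proof}

The next lemma turns \eqref{partition} into a polynomial bound on the growth of perturbations.

\begin{lemma}\label{lem:growth}
Let $q,F\ge0$ be continuous on $[0,T]$, and let $\cT$ be the set of endpoints of a partition of $[0,T]$ into $n$ intervals. Assume that, for some $B\ge0$ and $\Lambda\ge2$,
\begin{equation}
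\int_0^T\dist(t,\cT)\,q\,dt\le B,\qquad t^2q(t)\le\Lambda^2.
\end{equation}
Let $\xi$ be a $C^2$ curve in a normed space with $\xi(0)=\dot\xi(0)=0$ and $|\ddot\xi|\le q|\xi|+F$ on $[0,t]$. Then
\begin{equation}
|\xi(t)|+|\dot\xi(t)|\le(1+T)\big(2e^{2B+8}\Lambda\big)^{2n}\int_0^tF.
\end{equation}
\end{lemma}

\begin{proof}
By comparison, $|\xi|\le u$ and $|\dot\xi|\le\dot u$, where $\ddot u=qu+F$ and $u(0)=\dot u(0)=0$. The function $u$ is convex, so $u\le t\dot u$, and it suffices to bound $\dot u$. Let $[t_-,t_+]$ be an interval of the partition, with midpoint $t_m$.

On $[t_-,t_m]$ we set $\tau=t_-/\Lambda$, $\ell=t-t_-+\tau$ and $z=\Lambda\dot u(t_-)+\dot u$. Then $u\le t_-\dot u(t_-)+(t-t_-)\dot u\le\ell z$, and thus $\dot z\le\ell qz+F$. Where $t-t_-\le\tau$, we have $\ell q\le2/\tau$. Elsewhere, $\ell\le2\dist(t,\cT)$. Hence $\int\ell q\le2B+2$, and Gronwall's inequality gives
\begin{equation}
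\dot u(t)\le2\Lambda e^{2B+2}\Big(\dot u(t_-)+\int_{t_-}^tF\Big).
\end{equation}

On $[t_m,t_+]$ we set $\tau=t_+/\Lambda$, $\ell=t_+-t+\tau\in[\tau,t_+]$ and $z=u+\ell\dot u$. Then $\dot z=\ell(qu+F)\le\ell qz+t_+F$ and $z(t_m)\le2t_+\dot u(t_m)$. Since $t\ge t_+/2$, we have $q\le4/\tau^2$, and as before $\int\ell q\le2B+8$. Using $\tau\dot u\le z$, we find
\begin{equation}
\dot u(t)\le2\Lambda e^{2B+8}\Big(\dot u(t_m)+\int_{t_m}^tF\Big).
\end{equation}
The lemma follows by iterating over the $2n$ half intervals.
\end{proof}

\subsection{Cluster Estimates}

We first fix the parameters. We choose $\beta'\in(\beta,\frac23)$ for Theorem~\ref{thm1} and $\beta'\in(\beta,1)$ for Theorem~\ref{thm2}, depending only on $\beta$, and set
\begin{equation}
R=N^{-1/(\beta'd)}.
\end{equation}
There is $\sigma\in(0,\frac12]$, depending only on $\beta$, such that for all $d$ larger than a number depending only on $\beta$,
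\begin{equation}\label{param}
NR^{d-1}\le N^{-\sigma},\qquad N^{-1}R^{-\alpha-1}\le N^{-\sigma},\qquad d-\alpha-1\ge\sigma d,
\end{equation}
and, in the setting of Theorem~\ref{thm1},
\begin{equation}\label{param2}
N^3R^{2(d-1)}\le N^{-\sigma}.
\end{equation}
Indeed, up to errors $O(1/d)$, the three exponents of $N$ on the left-hand sides are at most $1-1/\beta'$, $\beta/\beta'-1$ and $3-2/\beta'$. We define
\begin{equation}
\kappa=\frac{\sigma^2}{10},\qquad k=\begin{cases}2&\text{for Theorem~\ref{thm1}},\\ \lceil1/\sigma\rceil+1&\text{for Theorem~\ref{thm2}}.\end{cases}
\end{equation}
Finally, we take $C_\beta$ so large that \eqref{dim} implies the bounds above, as well as
\begin{equation}\label{param3}
s\ge\max\Big(s_k,\frac d3\Big),\qquad\frac{6n_k\,(4T\sqrt L+2)}d\le\frac\kappa2.
\end{equation}
In particular, $N^{-3/d}\le\varepsilon\le R\le N^{-1/d}$ and $4/d<\kappa$.

Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. We split the force into $\Ksh(x)=\chi(|x|/R)K(x)$ and $\Klg=K-\Ksh$, with $\Klg(0)=0$. Then
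\begin{equation}\label{m}
|\nabla\Klg(x)|\le Cm(x),\qquad m(x):=(R+|x|)^{-\alpha-1}.
\end{equation}
The short-range part is $\Ksh=-\nabla\phi$, with $\phi(x)=\int_{|x|}^\infty\chi(r/R)r^{-s-1}dr$. This potential satisfies
\begin{equation}\label{phi}
0\le s\phi(x)\le x\cdot\Ksh(x)\le|x|^{-s}\le s\phi(x)+CN,
\end{equation}
where we used $(R/2)^{-s}\le CN$ in the last step.

The auxiliary dynamics is
\begin{equation}\label{aux}
\ddot Y_i=E(t,Y_i)+\frac1N\sum_{j\ne i}\Ksh(Y_i-Y_j),\qquad(Y_i,\dot Y_i)(0)=Z_i(0).
\end{equation}
For $A\subset\{1,\dots,N\}$, we write $Y^A=(Y^A_i)_{i\in A}$ for the solution of the same equations with only the particles in $A$ present. Its potential energy and its total energy are
\begin{equation}
U_A=\frac1N\sum_{\{i,j\}\subset A}\phi(Y^A_i-Y^A_j),\qquad H_A=\frac12\sum_{i\in A}|\dot Y^A_i|^2+U_A.
\end{equation}
Since $\dot H_A=\sum_i\dot Y^A_i\cdot E(t,Y_i^A)$, we have
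\begin{equation}\label{energy}
\Big|\sqrt{H_A(t)}-\sqrt{H_A(0)}\Big|\le C\sqrt{|A|}.
\end{equation}
Thus $Y^A$ exists on $[0,T]$. The flow preserves the Lebesgue measure on phase space, so we can regard this measure as a measure $\lambda_A$ on solutions.

The \emph{graph} of a solution on a time interval $J$ has an edge between two particles if their distance is at most $2R$ at some time in $J$. The components of the graph of $Y$ on $[0,T]$ are called \emph{clusters}. Since $\Ksh$ has range $R$, we have $Y_i=Y_i^A$ for every cluster $A$ and every $i\in A$.

We will use the following \emph{merging procedure}. Let a closed interval $J$ grow continuously, starting from a single point, and add the new edges one at a time. Whenever an edge joins two components $A'$ and $A''$, each of the sets $A'$, $A''$ and $A'\cup A''$ has a connected graph on the current interval $J$. Unless $J$ is a single point, each of these sets has also kept a distance of at least $2R$ from all other particles during $J$.

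\begin{lemma}\label{lem:volume}
Let $W\ge1$ and $|A|=j$. For a closed interval $J\subset[0,T]$, let $\cS_A(J)$ be the set of solutions $Y^A$ whose graph on $J$ is connected and whose speeds are at most $W$ on $J$. Then, for all $t\in J$, $i\in A$ and Borel sets $\Omega\subset\RRR^d$,
\begin{equation}
\lambda_A\big(\cS_A(J)\cap\{Y_i^A(t)\in\Omega\}\big)\le C(j,W)\,|\Omega|\,R^{(d-1)(j-1)}.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $j$. Consider first the solutions whose graph is already connected on $\{t\}$. All their positions at time $t$ are within $2jR$ of $Y_i^A(t)$, so they have measure at most $C|\Omega|R^{d(j-1)}$. This includes the case $j=1$.

For the other solutions, we apply the merging procedure to $J_\tau=J\cap[t-\tau,t+\tau]$. The last merger takes place at some $\tau_*>0$. It joins two sets $A'\ni i$ and $A''$ through a pair $l'\in A'$, $l''\in A''$ that has distance $2R$ at an endpoint of $J_{\tau_*}$. Let $\tau\ge\tau_*$ be the next integer multiple of $R/(2W)$. On $J_\tau$, the two sets still have distance at least $R$, so they do not interact. Hence their data at time $t$ belong to $\cS_{A'}(J_\tau)\times\cS_{A''}(J_\tau)$. Moreover, $|Y^{A'}_{l'}(t')-Y^{A''}_{l''}(t')|\le3R$ at an endpoint $t'$ of $J_\tau$.

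There are at most $C/R$ choices of $(A',l',l'',\tau,t')$. For each of them, we first integrate over the data of $A''$, using the induction hypothesis at time $t'$ with a ball of radius $3R$. Then we integrate over the data of $A'$. The total is at most
\begin{equation}
\frac CR\cdot R^dR^{(d-1)(|A''|-1)}\cdot|\Omega|R^{(d-1)(|A'|-1)}=C|\Omega|R^{(d-1)(j-1)}.\qedhere
\end{equation}
\end{proof}

Let $\cC_A$ be the event that the graph of $Y^A$ on $[0,T]$ is connected. It depends only on the initial data of the particles in $A$. Under $\QQQ$ the speeds are not bounded uniformly in $N$, and we need the following substitute for Lemma~\ref{lem:volume}.

\begin{lemma}\label{lem:pairs}
Let $A,A'$ be disjoint sets with one or two elements. For $i\in A$, $t\le T$, $x\in\RRR^d$ and $r\ge R$, we have
\begin{equation}\label{rooted}
\begin{aligned}
\QQQ(\cC_A)&\le CR^{(d-1)(|A|-1)},\\
\QQQ\big(\cC_A,\ |Y_i^A(t)-x|\le r\big)&\le Cr^dR^{(d-1)(|A|-1)}.
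\end{aligned}
\end{equation}
Moreover, for $i'\in A'$,
\begin{equation}\label{meet}
\QQQ\Big(\cC_A,\ \cC_{A'},\ \min_{t\le T}|Y^A_i-Y^{A'}_{i'}|\le2R\Big)\le CR^{(d-1)(|A|+|A'|-1)}.
\end{equation}
\end{lemma}

\begin{proof}
We call a measure $\mu$ on curves $\zeta:[0,T]\to\RRR^d$ a \emph{beam} with velocity $\omega\in\RRR^d$ if $|\zeta(0)|+\sup_t|\dot\zeta(t)-\omega|\le C$ holds $\mu$-almost everywhere, and $\mu(\zeta(t)\in\Omega)\le C|\Omega|$ for all $t$ and $\Omega$. A beam has mass at most $C$. Characteristics whose initial density is bounded by $C$ and supported in $\{|x|+|v-\omega|\le C\}$ form a beam, because $E$ is bounded and the flow preserves volume.

We claim that, on $\cC_A$, the curve $Y_i^A$ stays within $CR$ of a curve whose law is a superposition of beams with total weight at most $CR^{(d-1)(|A|-1)}$. This curve depends only on the initial data in $A$.

\medskip
\noindent\textbf{Step 1: The claim implies the lemma.} The bounds \eqref{rooted} are immediate. For \eqref{meet}, consider two beams with velocities $\omega$ and $\omega'$. Their curves can come within $CR$ of each other only for $t\le C/(1+|\omega-\omega'|)$, and their relative speed is at most $C(1+|\omega-\omega'|)$. So if they do, then they are within $CR$ at one of $C/R$ fixed times. In the product measure, this event has measure at most $CR^{d-1}$. Since the data in $A$ and $A'$ are independent, \eqref{meet} follows.

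\medskip
\noindent\textbf{Step 2: Proof of the claim.} For $|A|=1$ the claim is clear. Let $A=\{1,2\}$ and $z=Y_1^A-Y_2^A$, and let $M$ be a large constant. On the event $\phi(z(0))\le MN$, the speeds are bounded by \eqref{energy}, and the claim follows from Lemma~\ref{lem:volume}.

Now suppose that $\phi(z(0))>MN$. Then $r_0:=|z(0)|\le R$. We have $\ddot z=\frac2N\Ksh(z)+G$ with $|G|\le C$. Let $e=|\dot z|^2+\frac4N\phi(z)$ and $w^2=e(0)\ge4M$. As in \eqref{energy}, $|\sqrt e-w|\le C$, and thus $|z|\le Cw$. For large $M$, \eqref{phi} gives
\begin{equation}
\frac{d^2}{dt^2}|z|^2\ge2e-C|z|\ge w^2.
\end{equation}
Since $|\dot z(0)|\le C$, it follows for large $M$ that
\begin{equation}\label{explode}
|z(t)|^2\ge r_0^2-Cr_0t+\tfrac12w^2t^2\ge\tfrac14(r_0^2+w^2t^2).
\end{equation}
The same bound holds for the solution $z^0$ with $G=0$ and the same initial data. In particular, the two particles do not interact after the time $t_1=2R/w\le R$.

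By \eqref{phi}, $N^{-1}\le Cw^2r_0^s$. The bound \eqref{Klip} also holds for $\Ksh$, with another constant. So by \eqref{explode}, the difference $\xi=z-z^0$ satisfies
\begin{equation}
|\ddot\xi|\le p|\xi|+C,\qquad p(t)=\frac{Cw^2r_0^s}{(r_0+wt)^{s+2}},\qquad\int_0^\infty tp\,dt\le C.
\end{equation}
Using $|\xi(t)|\le t\sup_{[0,t]}|\dot\xi|$ and Gronwall's inequality, we get $|\dot\xi(t_1)|\le Ct_1\le CR$.

Let $\omega=\dot z^0(t_1)/2$, which depends only on $(z,\dot z)(0)$ and satisfies $|\omega|\le w/2$. Let $(x_c,v_c)$ be the initial position and velocity of the center of mass. Up to the time $t_1$, both particles stay within $CR$ of $x_c$, and at the time $t_1$ their velocities are $v_c\pm\omega+O(R)$. The same is true for the characteristics that start from $(x_c,v_c\pm\omega)$ at time zero. After $t_1$, the particles move in the Lipschitz field $E$ alone. Hence they stay within $CR$ of these characteristics on $[0,T]$.

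For fixed $(z,\dot z)(0)$, the density $f_0^{\otimes2}$ is a bounded function of $(x_c,v_c)$ with bounded support. So each of the two characteristics is distributed as a beam. The admissible values of $(z,\dot z)(0)$ have Lebesgue measure at most $CR^d$. This proves the claim.
\end{proof}

We can now collect the properties of the auxiliary dynamics. Let $\cB$ be the union of all clusters with more than one particle. For $i\notin\cB$ we have $Y_i=\bar X_i$.

\begin{lemma}\label{lem:good}
In the setting of either theorem, the following statements hold with probability at least $1-CN^{-\sigma/2}$. All initial distances are at least $N^{-3/d}$, all clusters have at most $k$ particles, and $|\cB|\le N^{1-\sigma/2}$. Moreover, for all $t\le T$ and $x\in\RRR^d$,
\begin{equation}\label{good1}
\Big|\frac1N\sum_{j=1}^N\Klg(x-Y_j(t))-E(t,x)\Big|\le N^{-2\kappa}
\end{equation}
and
\begin{equation}\label{good2}
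\frac1N\sum_{j=1}^Nm(x-Y_j(t))\le C,\qquad\frac1N\sum_{j\in\cB}m(x-Y_j(t))\le N^{-2\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: Size of the clusters.} Suppose that there is a cluster with more than $k$ particles. We apply the merging procedure to the intervals $[0,t]$, and stop when a set with more than $k$ elements is formed for the first time. This set is a union $A\cup A'$ with $|A|,|A'|\le k$. The events $\cC_A$, $\cC_{A'}$ and $\cC_{A\cup A'}$ all occur, and a particle of $Y^A$ comes within $2R$ of a particle of $Y^{A'}$.

In the setting of Theorem~\ref{thm1}, we have $k=2$. By \eqref{meet}, \eqref{param} and \eqref{param2}, such sets exist with probability at most
\begin{equation}
CN^3R^{2(d-1)}+CN^4R^{3(d-1)}\le CN^{-\sigma}.
\end{equation}
The probability that some initial distance is below $N^{-3/d}$ is at most $C/N$.

In the setting of Theorem~\ref{thm2}, the initial distances are at least $\varepsilon\ge N^{-3/d}$. Let $\pi_j$ be the probability that $j$ independent particles have mutual distances at least $\varepsilon$. Then $\pi_{j+1}\ge(1-CN\varepsilon^d)\pi_j$ for $j<N$, and $N\varepsilon^d\le N^{-\sigma}$. Consequently,
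\begin{equation}\label{ruelle}
\PPP\le e^{CN^{1-\sigma}}\QQQ,\qquad\PPP^{(j)}\le(1-CN\varepsilon^d)^{-j}f_0^{\otimes j}\le2^jf_0^{\otimes j},
\end{equation}
where $\PPP^{(j)}$ is the $j$-particle marginal. In this setting, we include in the event $\cC_A$ the condition that the initial distances within $A$ are at least $\varepsilon$. For $|A|\le2k$, we then have $H_A(0)\le C$ on $\cC_A$, so the speeds and positions are bounded by \eqref{energy}. By Lemma~\ref{lem:volume}, the bounds \eqref{rooted} now hold for all $|A|\le2k$. Hence a cluster with more than $k$ particles exists with probability at most
\begin{equation}
C\sum_{j=k+1}^{2k}N^jR^{(d-1)(j-1)}\le CN^{1-\sigma k}\le CN^{-\sigma}.
\end{equation}

From here on we treat both settings together. In both, \eqref{rooted} holds for $|A|\le k$, and the initial law obeys the upper bounds in \eqref{ruelle}. We work on the event that all initial distances are at least $N^{-3/d}$ and all clusters have at most $k$ particles. On this event, $|\cB|\le k\sum_{2\le|A|\le k}\one_{\cC_A}$. The right-hand side has expectation at most $CN^{1-\sigma}$. By Markov's inequality, $|\cB|\le N^{1-\sigma/2}$ outside an event of probability $CN^{-\sigma/2}$.

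\medskip
\noindent\textbf{Step 2: Short distances.} Let $r_*=N^{-1/d}$ and $l=\lceil\log N\rceil$, and fix $(t,x)$. Suppose that more than $kl$ of the points $Y_j(t)$ are within $2r_*$ of $x$. Then there are $l$ disjoint sets $A$ with $|A|\le k$, for each of which $\cC_A$ occurs and some $Y^A_i(t)$ is within $2r_*$ of $x$. Under $\QQQ$, these events are independent for disjoint sets. By \eqref{rooted} and \eqref{ruelle}, the probability is therefore at most
\begin{equation}
\frac1{l!}\Big(C\sum_{j=1}^kN^jr_*^dR^{(d-1)(j-1)}\Big)^l\le\frac{C^l}{l!},
\end{equation}
which decays faster than any power of $N$. By \eqref{energy}, all $|Y_j|$ and $|\dot Y_j|$ are at most $CN$. We can thus take a union bound over a grid of polynomially many points $(t,x)$. It shows that, outside an event of probability $C/N$, every ball of radius $r_*$ contains at most $C\log N$ of the points $Y_j(t)$, at all times. A ball of radius $r\ge r_*$ then contains at most $CNr^d\log N$ of them.

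Let $b=N^{-\sigma/(4d)}$. Summing over dyadic shells with radii between $r_*$ and $b$, and using \eqref{param}, we find for all $(t,x)$ that
\begin{align}\label{near}
\frac1N\sum_{j:\,|x-Y_j|\le b}m(x-Y_j)&\le C\log N\,\big(N^{-1}R^{-\alpha-1}+b^{d-\alpha-1}\big)\nonumber\\
&\le CN^{-\sigma^2/4}\log N.
\end{align}

\medskip
\noindent\textbf{Step 3: Long distances.} Let $\psi$ be either $m_b(x)=(b+|x|)^{-\alpha-1}$ or a component of $K_b(x)=(1-\chi(|x|/b))K(x)$. Then $\|\psi\|_\infty\le Cb^{-d}=CN^{\sigma/4}$. Under $\QQQ$, the points $\bar X_j(t)$ are independent with density $\rho_t$. For fixed $(t,x)$, Hoeffding's inequality gives
\begin{equation}
\QQQ\bigg(\Big|\frac1N\sum_{j=1}^N\psi(x-\bar X_j(t))-\psi*\rho_t(x)\Big|>N^{-\sigma/8}\bigg)\le2e^{-cN^{1-3\sigma/4}}.
\end{equation}
By \eqref{ruelle}, the same bound holds for $\PPP$, with a smaller $c$. The expression inside the absolute value is $O(N^{-1})$ for $|x|\ge N$, and its Lipschitz constant in $(t,x)$ is at most $CN$. By a union bound over a grid, outside an event of probability $C/N$ it is at most $2N^{-\sigma/8}$ for all $(t,x)$. The indices in $\cB$ contribute at most $|\cB|\,\|\psi\|_\infty/N\le CN^{-\sigma/4}$ to any such average. Hence
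\begin{equation}\label{far}
\Big|\frac1N\sum_{j=1}^N\psi(x-Y_j)-\psi*\rho_t(x)\Big|+\frac1N\sum_{j\in\cB}|\psi(x-Y_j)|\le CN^{-\sigma/8}.
\end{equation}

Finally, we have the pointwise bounds
\begin{equation}
m\le m\one_{|x|\le b}+Cm_b,\qquad|\Klg-K_b|\le Cm\one_{|x|\le b}.
\end{equation}
Since $\rho_t$ is bounded, $m_b*\rho_t\le C$ and $|(K-K_b)*\rho_t|\le Cb^{d-\alpha}\le CN^{-\sigma^2/4}$. As $2\kappa<\min(\sigma^2/4,\sigma/8)$, the bounds \eqref{good1} and \eqref{good2} follow from \eqref{near} and \eqref{far}.
\end{proof}

\subsection{Proof of Main Theorems}

\begin{proof}[Proof of Theorems~\ref{thm1} and \ref{thm2}]
We fix initial data for which the conclusions of Lemma~\ref{lem:good} hold. The rest of the argument is deterministic.

\medskip
\noindent\textbf{Control of a single cluster.} Let $A$ be a cluster with $|A|\ge2$, and set
\begin{equation}
q_A=\frac1N\sum_{\{i,j\}\subset A}|Y_i-Y_j|^{-s-2}.
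\end{equation}
By \eqref{phi} and \eqref{energy}, and since $3s\ge d$, we have $|Y_i-Y_j|^{-s}\le C(N+N^{3s/d})\le CN^{3s/d}$ for distinct $i,j\in A$. In other words,
\begin{equation}\label{mindist}
|Y_i(t)-Y_j(t)|\ge cN^{-3/d}.
\end{equation}
Next we use the pseudo-conformal quantity $P=\frac12\sum_{i\in A}|Y_i-t\dot Y_i|^2+t^2U_A$. A direct computation gives
\begin{equation}
\dot P=2tU_A-\frac tN\sum_{\{i,j\}\subset A}(Y_i-Y_j)\cdot\Ksh(Y_i-Y_j)-t\sum_{i\in A}(Y_i-t\dot Y_i)\cdot E(t,Y_i).
\end{equation}
By \eqref{phi} and $s\ge2$, this is at most $C\sqrt P$. As $P(0)\le C$, we get $t^2U_A\le C$, however large the initial energy is. Combining this with \eqref{phi} and \eqref{mindist}, we obtain
\begin{equation}\label{qsup}
t^2q_A(t)\le CN^{6/d}.
\end{equation}

The particles in $A$ solve \eqref{kbody} with $g=1/N$ and
\begin{equation}
G_i=E(t,Y_i)-\frac1N\sum_{j\in A}\Klg(Y_i-Y_j).
\end{equation}
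By \eqref{m} and \eqref{param}, the first inequality in \eqref{tidal} holds with the constant $h=L+CN^{-\sigma}$. The second one then holds on every interval of length at most $1/(4\sqrt h)$. We divide $[0,T]$ into at most $4T\sqrt L+2$ such intervals and apply Lemma~\ref{lem:partition} on each of them. This gives a partition of $[0,T]$ into $n\le n_k(4T\sqrt L+2)$ intervals, with set of endpoints $\cT_A$, such that
\begin{equation}\label{qint}
\int_0^T\dist(t,\cT_A)\,q_A\,dt\le C.
\end{equation}
By \eqref{qsup} and \eqref{qint}, Lemma~\ref{lem:growth} applies to $q=C(1+q_A)$, with $B\le C$ and $\Lambda=CN^{3/d}$. By \eqref{param3}, the resulting amplification factor is at most
\begin{equation}\label{ampl}
CN^{6n/d}\le CN^{\kappa/2}.
\end{equation}

\medskip
\noindent\textbf{Control of the forces.} Let $\xi_i=X_i-Y_i$, and define
\begin{equation}
D_1(t)=\max_{i\notin\cB}\big(|\xi_i|+|\dot\xi_i|\big),\qquad D_2(t)=\max_{i\in\cB}\big(|\xi_i|+|\dot\xi_i|\big),
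\end{equation}
with $D_2=0$ if $\cB$ is empty. Let $[0,T_*]\subset[0,T]$ be the largest interval on which $D_1+D_2\le N^{-4/d}$. On this interval, all $|\xi_i|$ are much smaller than $R$ and than the distance in \eqref{mindist}. In particular, $|X_i-X_j|>R$ if $i$ and $j$ belong to different clusters. For $i$ in a cluster $A$, we thus have
\begin{align}
\ddot\xi_i={}&\frac1N\sum_{j\in A\setminus\{i\}}\big[\Ksh(X_i-X_j)-\Ksh(Y_i-Y_j)\big]\nonumber\\
&+\frac1N\sum_{j=1}^N\big[\Klg(X_i-X_j)-\Klg(Y_i-Y_j)\big]\nonumber\\
&+\frac1N\sum_{j=1}^N\Klg(Y_i-Y_j)-E(t,Y_i).
\end{align}
By the mean value theorem, the first line is bounded by $Cq_A\max_{j\in A}|\xi_j|$. By \eqref{m} and \eqref{good2}, the second line is bounded by
\begin{equation}
\frac CN\sum_{j=1}^Nm(Y_i-Y_j)\big(|\xi_i|+|\xi_j|\big)\le C\big(|\xi_i|+D_1+N^{-2\kappa}D_2\big).
\end{equation}
By \eqref{good1}, the third line is bounded by $N^{-2\kappa}$. For $\xi_A=(\xi_i)_{i\in A}$, measured in the maximum norm over $i$, we have shown that
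\begin{equation}\label{xiA}
|\ddot\xi_A|\le C(1+q_A)|\xi_A|+CF,\qquad F:=D_1+N^{-2\kappa}D_2+N^{-2\kappa},
\end{equation}
where $q_A=0$ if $|A|=1$.

\medskip
\noindent\textbf{Gronwall estimate.} For the clusters with one particle, \eqref{xiA} gives $D_1(t)\le C\int_0^tF$. For the other clusters, Lemma~\ref{lem:growth} and \eqref{ampl} give $D_2(t)\le CN^{\kappa/2}\int_0^tF$. Hence $D=D_1+N^{-\kappa/2}D_2$ satisfies
\begin{equation}
D(t)\le C\int_0^t\big(D+N^{-2\kappa}\big)\qquad\text{for }t\le T_*.
\end{equation}
It follows that $D\le CN^{-2\kappa}$, and so
\begin{equation}
D_1+D_2\le CN^{-3\kappa/2}\le N^{-\kappa}<N^{-4/d}\qquad\text{on }[0,T_*].
\end{equation}
By continuity, $T_*=T$. Thus every $Z_i$ stays within $N^{-\kappa}$ of $(Y_i,\dot Y_i)$ on $[0,T]$.

For $i\notin\cB$ we have $(Y_i,\dot Y_i)=\bar Z_i$, and $|\cB|\le N^{1-\sigma/2}\le N^{1-\kappa}$. This proves \eqref{main} on the event of Lemma~\ref{lem:good}, which has probability at least $1-CN^{-\kappa}$.
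\end{proof}

\end{document}
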